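# The sphere-covering bound for insertion and deletion codes of arbitrary radius

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, over every fixed alphabet, covering insertion codes attain the sphere-covering bound up to a polynomial factor, whatever the number of insertions. In particular, if a fraction $\rho<1-1/q$ of the symbols is inserted, the optimal rate is exactly $1-H_q(\rho)$. Covering deletion codes have the same optimal rate. The proof rests on a new LYM-type inequality for the distinct subsequences of a word. The same inequality gives a Hamming-type upper bound for deletion-correcting codes, which we then improve by an exponential factor. For binary codes correcting a fraction $0.3$ of deletions, this lowers the upper bound on the rate from about $0.170$ to $0.041$.

## I. Introduction

Fix integers $q\ge2$ and $k>r\ge1$. Put $[q]=\{0,\dots,q-1\}$ and $R=k-r$. For a word $x\in[q]^k$, let $\mathrm{Sub}_r(x)$ be the set of words of length $r$ that occur in $x$ as subsequences.

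**Definition 1.** A *covering $R$-insertion code* is a set $C\subseteq[q]^r$ that meets $\mathrm{Sub}_r(x)$ for every $x\in[q]^k$. A *covering $R$-deletion code* is a set $C\subseteq[q]^k$ such that the sets $\mathrm{Sub}_r(x)$, $x\in C$, have union $[q]^r$. The minimum sizes of such codes are denoted by $S(q,k,r)$ and $S'(q,k,r)$, respectively. An *$R$-deletion-correcting code* is a set $C\subseteq[q]^k$ such that the sets $\mathrm{Sub}_r(x)$, $x\in C$, are pairwise disjoint. Its maximum size is denoted by $P(q,k,r)$.

If $k\ge qr$, both covering problems are trivial. The $q$ constant words form an optimal covering insertion code, and one periodic word contains all of $[q]^r$. The range of interest is therefore $R<(1-1/q)k$.

Every word in $[q]^r$ has exactly
$$V=\sum_{i=0}^{R}\binom ki(q-1)^i \tag{1}$$
supersequences of length $k$ [2], [14]. This gives the *sphere-covering bound* $S(q,k,r)\ge q^k/V$, and the basic question is how close to the truth it is.

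For fixed $R$ and growing length, Lenz et al. [11] showed that the bound is tight up to a factor $O(R\log R)$, and proved a similar result for binary covering deletion codes. For fixed $k,r$ and $q\to\infty$, Pikhurko, Verbitsky and Zhukovskii [18] identified the limit of $S(q,k,r)/q^r$ with the Turán density $t(k,r)$. Recent work on this regime includes [6], [15], [17], [20].

We treat all radii at once, including $R$ proportional to $k$. The difficulty is that $|\mathrm{Sub}_r(x)|$ depends on $x$ in a complicated way and varies by exponential factors. The counting argument that settles the Hamming metric therefore does not apply. Nevertheless, the answer is the same as for that metric. Let
$$H_q(\rho)=\rho\log_q(q-1)-\rho\log_q\rho-(1-\rho)\log_q(1-\rho).$$

**Theorem 2.** *Suppose that $\sigma=\frac{qR}{(q-1)k}<1$. Then*
$$\frac{q^k}{V}\le S(q,k,r)\le\frac{1+\ln V}{1-\sigma}\cdot\frac{q^k}{V}$$
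*and*
$$\frac{1-\sigma}{k+1}\cdot\frac{q^k}{V}\le S'(q,k,r)\le(1+\ln V)\,\frac{q^k}{V}.$$
*Consequently, if $q$ is fixed, $k\to\infty$ and $R/k\to\rho<1-1/q$, then both $\frac1k\log_qS(q,k,r)$ and $\frac1k\log_qS'(q,k,r)$ tend to $1-H_q(\rho)$.*

Thus the two covering problems, which are not equivalent [20], have the same optimal rate. The factor $\ln V$ grows with $q$, so Theorem 2 gives no new bound on Turán densities.

Our method also applies to packings.

**Theorem 3.** *For all $q\ge2$ and $k>r\ge1$,*
$$P(q,k,r)\le\frac{q^k}{(q-1)^R\binom{k-1}{R}}.$$

For fixed $R$, this is asymptotically Levenshtein's classical bound [12], [13]. Cullina and Kiyavash [3] improved that bound when $R$ is fixed and exceeds $q$. For $R=1$, Theorem 3 is due to Kulkarni and Kiyavash [10], whose fractional covering approach we follow (see also [4], [5]). The new feature is that Levenshtein's expression remains valid, with no error term, for every $R$.

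For $0<\delta<1-1/q$, define the optimal rate of deletion-correcting codes by
$$p_q(\delta)=\limsup_{k\to\infty}\frac1k\log_qP\bigl(q,k,k-\lceil\delta k\rceil\bigr).$$
Yasunaga [21] proved that $p_q(\delta)\le(1-H_q(\delta))/(1-\delta)$. To our knowledge, this was the best bound for binary codes, except for $\delta$ extremely close to $1/2$, where Guruswami, He and Li [7] showed that the rate vanishes. Theorem 3 gives $p_q(\delta)\le1-H_q(\delta)$. We go further.

**Theorem 4.** *For $q\ge2$ and $0<\delta<1-1/q$, we have*
$$p_q(\delta)\le\max\bigl(H_q(m)-H_q(\rho)\bigr)<1-H_q(\delta),$$
*where the maximum is over all pairs $(\rho,m)$ with $\delta\le\rho\le m\le1$ and*
$$(q-1)(\rho-\delta)(m-\delta+m\delta)=(m-\delta)\rho^2 .$$

Approximate values of the three bounds for $q=2$ are as follows.

| $\delta$ | 0.1 | 0.2 | 0.3 | 0.4 |
|---|---|---|---|---|
| Yasunaga [21] | 0.590 | 0.348 | 0.170 | 0.048 |
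| Theorem 3 | 0.531 | 0.278 | 0.119 | 0.029 |
| Theorem 4 | 0.497 | 0.197 | 0.041 | 0.003 |

Theorems 2 and 4 show that, at every relative radius in $(0,1-1/q)$, the packing and covering numbers differ by an exponential factor. We do not determine $p_q(\delta)$ itself.

Section II introduces a random deletion process and establishes its basic properties. Section III derives from them our main tool, Theorem 9. Theorems 2 and 3 are proved in Section IV, and Theorem 4 in Section V.

## II. Preliminary lemmas

We use the following theorem of Lovász [16] and Stein [19].

**Lemma 5.** *Let $\mathcal F$ be a family of subsets of a finite set $U$, each of size at most $\Delta$. Suppose that the members of $\mathcal F$ have non-negative weights with sum $W$, and that the members containing any given element of $U$ have total weight at least $1$. Then $U$ is the union of at most $(1+\ln\Delta)W$ members of $\mathcal F$.*

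Let $\nu(y)$ be the number of runs of a word $y$, that is, of maximal blocks of equal symbols.

Fix $\zeta\in[0,1]$. The *deletion process* reads a word $x$ from left to right and maintains a *state*. The initial state is either a symbol of $[q]$ or a special symbol $*\notin[q]$.

- If the current symbol equals the state, it is kept.
- Otherwise the process makes an independent random *decision*. With probability $\zeta$, the symbol is deleted and the state is unchanged. With probability $1-\zeta$, the symbol is kept and becomes the new state.

The output is the word formed by the kept symbols. The next lemma is a form of the classical uniqueness of greedy embeddings.

**Lemma 6.** *Let $x$ have length $k$, and let the initial state be $y_0$. A word $y=y_1\dots y_\ell$ is the output of at most one execution of the process. This execution has probability $\zeta^{k-\ell}(1-\zeta)^K$, where $K$ is the number of indices $1\le i\le\ell$ with $y_i\ne y_{i-1}$. If $y_0=*$, then every subsequence $y$ of $x$ is the output of an execution, and $K=\nu(y)$.*

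*Proof.* A set of positions $i_1<\dots<i_\ell$ is the set of kept positions in some execution if and only if no deleted symbol equals the last kept symbol before it, and no symbol before position $i_1$ equals $y_0$.

Given the output $y$, the first condition says that $i_\ell$ is the last occurrence of $y_\ell$ in $x$, that $i_{\ell-1}$ is the last occurrence of $y_{\ell-1}$ before $i_\ell$, and so on. This rule determines the positions uniquely, and it succeeds whenever $y$ is a subsequence of $x$. The second condition is void if $y_0=*$.

Finally, every deletion results from a decision, and the decisions to keep correspond to the indices with $y_i\neq y_{i-1}$. ∎

Let $T_j(x,b)$ be the probability that the process, run on $x$ from the state $b$, deletes at least $j$ symbols. This is a polynomial in $\zeta$, equal to $1$ for $j\le0$. For a symbol $c\in[q]$, we have
$$T_j(cx,b)=\begin{cases}T_j(x,b)&\text{if }c=b,\\ \zeta\,T_{j-1}(x,b)+(1-\zeta)\,T_j(x,c)&\text{if }c\ne b.\end{cases}\tag{2}$$

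**Lemma 7.** *For every word $x$, symbol $c$, state $b$ and integer $j$, we have $T_j(cx,b)\ge T_j(x,b)$.*

*Proof.* We use induction on the length of $x$. The statement is clear if $x$ is empty or $c=b$. Let $c\ne b$ and $x=ex'$, where $e$ is a symbol. In each of the following three cases we apply (2) and the induction hypothesis for $x'$.

If $e=b$, then
$$\begin{aligned}T_j(cx,b)&=\zeta T_{j-1}(x',b)+(1-\zeta)T_j(bx',c)\\&\ge\zeta T_{j-1}(x',b)+(1-\zeta)T_j(x',c)\\&=T_j(cx',b)\ge T_j(x',b)=T_j(x,b).\end{aligned}$$

If $e=c$, then
$$\begin{aligned}T_j(cx,b)&=\zeta T_{j-1}(cx',b)+(1-\zeta)T_j(x',c)\\&\ge\zeta T_{j-1}(x',b)+(1-\zeta)T_j(x',c)=T_j(x,b).\end{aligned}$$

If $e\notin\{b,c\}$, then expanding twice gives
$$\begin{aligned}T_j(cx,b)={}&\zeta\bigl[\zeta T_{j-2}(x',b)+(1-\zeta)T_{j-1}(x',c)\bigr]\\&+(1-\zeta)\bigl[\zeta T_{j-1}(x',e)+(1-\zeta)T_j(x',e)\bigr].\end{aligned}$$
The first bracket equals $T_{j-1}(cx',b)$, which is at least $T_{j-1}(x',b)$. The second is at least $T_j(x',e)$, because $T_{j-1}\ge T_j$. Hence the sum is at least $T_j(ex',b)=T_j(x,b)$. ∎

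## III. A weighted count of subsequences

Let $p_j(x,b)=T_j(x,b)-T_{j+1}(x,b)$ be the probability of exactly $j$ deletions. The following differential inequality is the key step.

**Lemma 8.** *For every word $x$, state $b$ and integer $j\ge0$,*
$$\zeta(1-\zeta)\,\frac{\mathrm d}{\mathrm d\zeta}T_j(x,b)\le j\,p_j(x,b).$$

*Proof.* Both sides vanish if $j=0$ or $x$ is empty. We use induction on the length of $x$. Let $j\ge1$ and $x=cx'$. If $c=b$, the statement reduces to that for $x'$.

Suppose that $c\ne b$. Differentiating (2) and applying the induction hypothesis to both terms, we get
$$\begin{aligned}\zeta(1-\zeta)\frac{\mathrm d}{\mathrm d\zeta}T_j(x,b)\le{}&\zeta(1-\zeta)\bigl(T_{j-1}(x',b)-T_j(x',c)\bigr)\\&+\zeta(j-1)\,p_{j-1}(x',b)+(1-\zeta)\,j\,p_j(x',c).\end{aligned}$$
On the other hand,
$$j\,p_j(x,b)=\zeta\,j\,p_{j-1}(x',b)+(1-\zeta)\,j\,p_j(x',c).$$
Subtracting the right-hand side of the first formula from that of the second leaves
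$$\zeta\Bigl[p_{j-1}(x',b)-(1-\zeta)\bigl(T_{j-1}(x',b)-T_j(x',c)\bigr)\Bigr]=\zeta\bigl[T_j(cx',b)-T_j(x',b)\bigr].$$
This is non-negative by Lemma 7. ∎

**Theorem 9.** *For every $x\in[q]^k$ and every $1\le r<k$,*
$$\sum_{y\in\mathrm{Sub}_r(x)}\binom{\nu(y)+R-1}{R}^{-1}\ge1 .$$

*Proof.* Run the process from the state $*$. Nothing is deleted when $\zeta=0$, and everything is deleted when $\zeta=1$. Thus $T_R(x,*)$ takes the values $0$ and $1$ at these two points. By Lemma 6,
$$p_R(x,*)=\sum_{y\in\mathrm{Sub}_r(x)}\zeta^R(1-\zeta)^{\nu(y)}.\tag{3}$$
Lemma 8 now gives
$$1=\int_0^1\frac{\mathrm d}{\mathrm d\zeta}T_R(x,*)\,\mathrm d\zeta\le\sum_{y\in\mathrm{Sub}_r(x)}R\int_0^1\zeta^{R-1}(1-\zeta)^{\nu(y)-1}\,\mathrm d\zeta .$$
The summand equals $R!\,(\nu(y)-1)!/(\nu(y)+R-1)!$, as required. ∎

The inequality is sharp. If all runs of $x$ are longer than $R$, then $\mathrm{Sub}_r(x)$ consists of $\binom{\nu(x)+R-1}{R}$ words, each with $\nu(x)$ runs.

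## IV. Covering codes and a Hamming-type bound

Give each $y\in[q]^r$ the weight $w(y)=\binom{\nu(y)+R-1}{R}^{-1}$, and let $W$ be the sum of all these weights.

**Lemma 10.** *We have*
$$W\le\frac{q^k}{(q-1)^R\binom{k-1}R}.$$
*If $\sigma<1$, then also $W\le q^k/((1-\sigma)V)$.*

*Proof.* There are $q(q-1)^i\binom{r-1}{i}$ words of length $r$ with $i+1$ runs. Using $\binom{k-1}{R}\binom{r-1}{i}=\binom{k-1}{R+i}\binom{R+i}{R}$, we obtain
$$W=\frac{q}{(q-1)^R\binom{k-1}R}\sum_{i=0}^{r-1}\binom{k-1}{R+i}(q-1)^{R+i}.$$
The last sum is at most $q^{k-1}$, which proves the first bound.

In (1), the ratio of each term to the next is at most $R/((q-1)r)$, which is less than $1$ if $\sigma<1$. Therefore
$$V\le\frac{(q-1)^R\binom kR}{1-R/((q-1)r)}=\frac{(q-1)^R\binom{k-1}R}{1-\sigma},$$
and the second bound follows. ∎

*Proof of Theorem 3.* For the codewords $x$ of a deletion-correcting code, the sets $\mathrm{Sub}_r(x)$ are disjoint. Each of them has weight at least $1$ by Theorem 9. Hence $P(q,k,r)\le W$, and Lemma 10 applies. ∎

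*Proof of Theorem 2.* The lower bound on $S$ is the sphere-covering bound. For the upper bound, consider for each $y\in[q]^r$ the set of its $V$ supersequences of length $k$, with weight $w(y)$. By Theorem 9, these sets satisfy the hypothesis of Lemma 5 with $U=[q]^k$. Thus $S(q,k,r)\le(1+\ln V)W$, and Lemma 10 applies.

Next, give each set $\mathrm{Sub}_r(x)$, $x\in[q]^k$, the weight $1/V$. Every $y\in[q]^r$ receives total weight exactly $1$, and each set has at most $\binom kR\le V$ elements. Lemma 5 yields the upper bound on $S'$.

For the lower bound on $S'$, take $\zeta=\sigma$ and put $\rho=R/k$. The sum in (3) is a probability, so it is at most $1$ for every $x$. Summing over the codewords of a covering deletion code gives
$$S'(q,k,r)\ge\sum_{y\in[q]^r}\sigma^R(1-\sigma)^{\nu(y)}=q\,\sigma^R(1-\sigma)\bigl(1+(q-1)(1-\sigma)\bigr)^{r-1}.$$
Since $1+(q-1)(1-\sigma)=q(1-\rho)$, the right-hand side is at least
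$$(1-\sigma)\,q^k\,\frac{\rho^R(1-\rho)^r}{(q-1)^R}.$$
It remains to use $\binom kR\rho^R(1-\rho)^r\ge1/(k+1)$ and $V\ge\binom kR(q-1)^R$.

The statement about rates follows from the standard estimate $q^{kH_q(R/k)}/(k+1)\le V\le q^{kH_q(R/k)}$. ∎

The weights $1/V$ used above also form a fractional packing of the sets $\mathrm{Sub}_r(x)$. So the optimum of the linear program of [10], known as the generalized sphere-packing bound, lies between $q^k/V$ and $q^k/((1-\sigma)V)$. In particular, no choice of weights in that program can improve the exponent in Theorem 3.

## V. A further improvement for deletion-correcting codes

We now adapt the Elias–Bassalygo argument. We delete more symbols than the code can correct and show that few codewords can lead to the same output. Johnson-type bounds for insertions and deletions appear in [8], and Yasunaga [21] combined such a bound with insertions. Our argument uses deletions. It exploits a constraint that the deletion process imposes on the lengths of the deleted stretches.

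*Proof of Theorem 4.* Put $\theta=1/(q-1)$, and define a continuous function $\gamma:[0,1]\to[0,1]$ by
$$\gamma(m)=\frac{m-\delta}{m-\delta+m\delta}\quad\text{for }m\ge\delta,\qquad\gamma(m)=0\quad\text{for }m\le\delta .$$
Let $F(\rho,m)=\rho-\theta\gamma(m)\rho^2$. The maximum in the theorem is taken over the compact set
$$Z=\{(\rho,m):0\le\rho\le m\le1,\ F(\rho,m)=\delta\},$$
which contains $(\delta,\delta)$.

We first check the strict inequality. Suppose that $(\rho,m)\in Z$ and $H_q(m)>H_q(\rho)$. Then $m>\rho\ge\delta$, so $\gamma(m)>0$ and hence $\rho>\delta$. Also $\rho<1-1/q$, because $H_q$ decreases on $[1-1/q,1]$. Thus $H_q(m)-H_q(\rho)<1-H_q(\delta)$.

Now fix $0<\varepsilon<\delta$ and an integer $J$ with $(1-\varepsilon)^{2J}\le\varepsilon/2$. Let $C\subseteq[q]^k$ be an $R$-deletion-correcting code with $R=\lceil\delta k\rceil$. All asymptotic notation refers to $k\to\infty$ and is uniform over codewords and over $\zeta\in[0,1-\varepsilon]$.

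Run the deletion process on $x\in C$ from the state $y_0=0$. Let $D$ be the number of deletions, $M$ the number of decisions, and $K=M-D$. Let $y=y_1\dots y_{k-D}$ be the output.

For $0\le i<k-D$, the *$i$-th gap* is the possibly empty word deleted between $y_i$ and $y_{i+1}$. None of its symbols equals $y_i$. We call the gap *outer* if $y_{i+1}\ne y_i$, and *inner* otherwise. There are $K$ outer gaps and $k-M$ inner gaps. Let $u_j$ and $v_j$ be the numbers of outer and inner gaps, respectively, of length at least $j$.

Finally, let $A_j$ be the number of decisions made at moments when at least $j$ symbols have been deleted since the last kept symbol (or since the start, if none has been kept). Note that $u_0=K$ and $A_0=M$.

*Claim A.* For large $k$, with probability at least $1/2$, all of the following hold up to an additive error of at most $k^{2/3}$:
$$D=\mathsf ED,\qquad M=\mathsf EM,$$
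$$u_j=(1-\zeta)A_j\qquad(0\le j\le J),\tag{4}$$
$$u_j+v_j=\zeta(A_{j-1}-A_j)\qquad(1\le j\le J).\tag{5}$$

*Proof of Claim A.* By Chebyshev's inequality, it suffices to show that each difference has second moment $O(k)$.

The number $u_j$ counts the decisions to keep among the $A_j$ decisions in the definition of $A_j$. So the difference in (4) is the final value of a martingale that starts at $0$ and has $k$ increments bounded by $1$. Similarly, $u_j+v_j$ counts the decisions to delete that are made after exactly $j-1$ consecutive deletions. The error in this count is at most $1$ and comes from the symbols after $y_{k-D}$. This gives the bound for (5).

For $D$ and $M$, attach an independent coin to each position of $x$, showing "delete" with probability $\zeta$. The process consults the coin whenever it makes a decision. After a position whose coin shows "keep", the state is the symbol at that position, regardless of the past. So resampling one coin changes $D$ and $M$ by at most $G+1$, where $G$ is the distance to the next coin showing "keep" or to the end of the word. Since $\mathsf E(G+1)^2=O(\varepsilon^{-2})$, the Efron–Stein inequality [9] shows that both variances are $O(k)$. ◁

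We choose $\zeta$ separately for each codeword. The quantity $F(\mathsf ED/k,\mathsf EM/k)$ is continuous in $\zeta$ and vanishes at $\zeta=0$. Let $\zeta_x$ be the least $\zeta\in[0,1-\varepsilon]$ at which it equals $\delta-\varepsilon$. If there is no such value, let $\zeta_x=1-\varepsilon$.

The *type* of an execution is the tuple $(D,M,u_1,\dots,u_J,v_1,\dots,v_J)$. Call a type *admissible* if it belongs to an execution that satisfies the conclusions of Claim A for some $x\in C$ with $\zeta=\zeta_x$.

Consider an admissible type, and put $\rho=D/k$ and $m=M/k$. Then
$$F(\rho,m)\le\delta-\varepsilon+o(1).\tag{6}$$
Moreover, since $\mathsf ED=\zeta\,\mathsf EM$, the point $(\rho,m)$ is at distance $o(1)$ from the set
$$Z_\varepsilon=\{(\rho,m):0\le\rho\le m\le1,\ F(\rho,m)=\delta-\varepsilon\text{ or }\rho=(1-\varepsilon)m\}.$$

*Claim B.* Let $k$ be large, and fix an admissible type with $D>R$. Then
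$$Q:=\sum_{j=1}^J\theta^j\left(\frac{u_j^2}{kK}+\frac{v_j^2}{k(k-M)}\right)\ge\rho-\delta,$$
where $0/0$ is read as $0$.

*Proof of Claim B.* We have $m\ge\rho>\delta$. Put $z=\rho/m$. By (4) with $j=0$, we have $z=\zeta+o(1)\le1-\varepsilon+o(1)$. Define
$$a_j=\frac{u_j}{(1-z)k},\qquad b_j=\frac{v_j}k .$$
Then $a_0=m$, and (4) gives $a_j=A_j/k+o(1)$. Hence (5) becomes
$$a_j+b_j=z\,a_{j-1}+o(1).\tag{7}$$
In particular, $a_J\le(1-\varepsilon)^J+o(1)$.

Write $\gamma=\gamma(m)$ and $\alpha=(m-\delta)/m^2$. A direct calculation shows that $1/\gamma=1/\alpha+1-m$. By the Cauchy–Schwarz inequality and (7),
$$\alpha a_j^2+\frac{b_j^2}{1-m}\ge\gamma(a_j+b_j)^2=\gamma z^2a_{j-1}^2+o(1).$$
This also holds if $m=1$, in which case $b_j=0$.

Since $K=(1-z)mk$, we have
$$\frac{u_j^2}{kK}=\frac{(1-z)a_j^2}{m}=\left(\alpha-\frac{\rho-\delta}{m^2}\right)a_j^2 .$$
For large $k$, inequality (6) gives $(\rho-\delta)/m^2\le\theta\gamma z^2$. Consequently,
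$$\begin{aligned}Q&\ge\gamma z^2\sum_{j=1}^J\bigl(\theta^ja_{j-1}^2-\theta^{j+1}a_j^2\bigr)+o(1)\\&\ge\theta\gamma\rho^2-(1-\varepsilon)^{2J}+o(1).\end{aligned}$$
By (6) and the choice of $J$, this is at least $\rho-\delta+\varepsilon/2+o(1)$. ◁

*Claim C.* Let $k$ be large. For every admissible type and every word $y$, at most $R+1$ codewords have an execution of this type with output $y$.

*Proof of Claim C.* Suppose that there are $L\ge1$ such codewords. By Lemma 6, their gaps are determined. If $D\le R$, then $L=1$, because $C$ corrects $R$ deletions. So let $D>R$.

For two of these codewords $x$ and $x'$, let $\langle x,x'\rangle$ be the sum, over all $i$, of the length of the longest common prefix of their $i$-th gaps. Inserting these prefixes into $y$ gives a common subsequence of $x$ and $x'$ of length $k-D+\langle x,x'\rangle$. Therefore
$$\langle x,x'\rangle\le D-R-1\quad\text{for }x\ne x',\qquad\langle x,x\rangle\le D .$$

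Let $N(i,g)$ be the number of our codewords whose $i$-th gap begins with the non-empty word $g$. Then
$$\sum_{x,x'}\langle x,x'\rangle=\sum_{i,g}N(i,g)^2 .$$
Fix a length $j\le J$ for $g$. There are $K(q-1)^j$ possible pairs $(i,g)$ with an outer gap, and the corresponding numbers $N(i,g)$ sum to $Lu_j$. There are $(k-M)(q-1)^j$ possible pairs with an inner gap, and their numbers sum to $Lv_j$. By the Cauchy–Schwarz inequality and Claim B,
$$\sum_{x,x'}\langle x,x'\rangle\ge L^2kQ\ge L^2(D-R).$$
Comparing the two estimates, we get $L(D-R)\le D+(L-1)(D-R-1)$, that is, $L\le R+1$. ◁

We can now count the codewords. By Claim A, each codeword $x$, run with $\zeta=\zeta_x$, produces an admissible type with probability at least $1/2$. Whatever $\zeta$ is, an execution of a given type has probability
$$\zeta^D(1-\zeta)^{M-D}\le\binom MD^{-1}.$$
Its output is one of $\binom{k-D}{M-D}(q-1)^{M-D}$ words. Summing over all codewords and using Claim C, we obtain
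$$\frac{|C|}2\le(R+1)\sum\frac{\binom{k-D}{M-D}(q-1)^{M-D}}{\binom MD}=(R+1)\sum\frac{\binom kM(q-1)^M}{\binom kD(q-1)^D},$$
where both sums run over admissible types. There are at most $(k+1)^{2J+2}$ types, and each term of the last sum is at most $(k+1)q^{k(H_q(m)-H_q(\rho))}$. Hence
$$p_q(\delta)\le\max_{(\rho,m)\in Z_\varepsilon}\bigl(H_q(m)-H_q(\rho)\bigr).$$

As $\varepsilon\to0$, every limit point of the sets $Z_\varepsilon$ either lies in $Z$ or satisfies $\rho=m$. In the latter case $H_q(m)-H_q(\rho)=0$, and this value is also attained at $(\delta,\delta)\in Z$. The theorem follows by compactness. ∎
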